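\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\yes}{\mathsf{yes}}
\newcommand{\no}{\mathsf{no}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\head}[1]{\par\vspace{2mm}\noindent{\bf #1\ }}

\title{Lower Bounds Beyond Sketching: Streaming Max-$k$AND,\\ Symmetric Predicates, and Monarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chou, Golovnev, Sudan, and Velusamy determined how well every constraint satisfaction problem on $n$ variables can be approximated by a \emph{sketch} of $o(\sqrt n)$ bits, and left open whether a general one-pass streaming algorithm can do better. We prove that it cannot for any symmetric Boolean predicate applied to literals. In particular, the streaming threshold of Max-3AND is exactly $2/9$, and the threshold of Max-$k$AND is determined for every $k$. We also prove that the monarchy predicate on $k\ge5$ literals is approximation resistant for $o(\sqrt n)$-space streaming algorithms. This settles Conjectures 6 and 7 in Singer's list of nine. For general CSPs the answer is the opposite: on Max-2AND over any alphabet of size at least $6$, an $O(\log n)$-space streaming algorithm beats every $o(\sqrt n)$-space sketch.

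The obstacle to the lower bounds is that a streaming algorithm can store a constraint and watch all later occurrences of its variables. Our gadgets, which resemble the equal-sum gadgets of Zhang, are sets of constraints that agree on everything the remainder of the stream can expose. The main new ingredient is an ordering of the literals, in alternating runs of geometrically growing length, that keeps the variables biased and yet makes their later occurrences uninformative.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In a streaming constraint satisfaction problem (CSP), constraints on $n$ variables arrive one at a time, and an algorithm with small memory must estimate the largest fraction that can be satisfied simultaneously. The best understood algorithms for this task are \emph{sketches}, in which the summaries of two streams can be merged into a summary of their concatenation. Chou, Golovnev, Sudan, and Velusamy~\cite{CGSV24} showed that each CSP has a sketching threshold: ratios below it are attainable in polylogarithmic space, and ratios above it need sketches of $\Omega(\sqrt n)$ bits.

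A streaming algorithm need not be a sketch. Consider Max-3AND, where each constraint is a conjunction of three literals. Its sketching threshold is $2/9$~\cite{BHP22}. In the hard instances, every variable has a hidden bit, and about two thirds of its literals agree with that bit. In one case the three literals of a constraint are all true or all false. In the other case exactly two are true. A streaming algorithm tells these instances apart easily. It stores an early constraint, learns the three hidden bits from the signs of later occurrences, and counts the true literals. (That these instances can be distinguished was observed by Saxena; see~\cite{Sin25}.)

The known way around this attack is the \emph{padded one-wise pair} of~\cite{CGSV21,CGSV24}. It proves the streaming hardness of Max-3AND only above a ratio of about $0.236$, and it provably cannot reach $2/9$~\cite{BHP22}. That $2/9$ is nevertheless the streaming threshold is Conjecture~6 in Singer's list~\cite{Sin25}, where it is traced to~\cite{BHP22}. Conjecture~7 of the same list concerns the \emph{monarchy} predicate, in which the first literal decides the outcome unless all the others oppose it. For $k\ge5$ literals, no $o(\sqrt n)$-space sketch beats the trivial ratio $1/2$~\cite{CGS22a}, and the conjecture asserts the same for streaming algorithms. Both are cases of a question left open in~\cite{CGSV24} and raised again in~\cite{STV26}: \emph{below $\sqrt n$ space, can a streaming algorithm approximate a CSP better than every sketch?}

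We prove both conjectures, and we answer the general question with an explicit separation.

\head{Our Results.}
For $f:\{\pm1\}^k\to\{0,1\}$, let Max-CSP$(f)$ be the problem whose constraints apply $f$ to literals, and let $\alpha(f)$ be its sketching threshold. Call $f$ \emph{transitive} if it is invariant under a transitive group of permutations of its coordinates. Every symmetric predicate is transitive.

\begin{theorem}[Theorem~\ref{thm:symmetric}]
For every nonconstant transitive $f$ and every $\eps>0$, any one-pass streaming algorithm that $(\alpha(f)+\eps)$-approximates Max-CSP$(f)$ uses $\Omega(\sqrt n)$ bits. In particular, this holds for $(2/9+\eps)$-approximating Max-3AND.
\end{theorem}

The ratio $\alpha(f)-\eps$ is attained in $O(\log n)$ space~\cite{CGSV21}, so the threshold is exact. For Max-$k$AND it equals $\alpha'_k:=2^{-(k-1)}(1-k^{-2})^{(k-1)/2}$ when $k\ge3$ is odd, and $2\alpha'_{k+1}$ when $k$ is even~\cite{BHP22}.

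Monarchy is not transitive, but the same construction covers it.

\begin{theorem}[Theorem~\ref{thm:monarchy}]
For every $k\ge5$ and $\eps>0$, any one-pass streaming algorithm that $(1/2+\eps)$-approximates Max-$k$Monarchy uses $\Omega(\sqrt n)$ bits.
\end{theorem}

Both results follow from a single hardness criterion, Theorem~\ref{thm:main}, which contains the Boolean padded one-wise criterion as a special case. Proving it is the main work of the paper.

Our last result shows that sketching lower bounds do not always extend. In Max-2AND$_q$, the variables take values in $[q]:=\{1,\ldots,q\}$, and each constraint has the form $(x_v=a)\wedge(x_{v'}=a')$.

\begin{theorem}[Theorems~\ref{thm:algorithm} and~\ref{thm:sketch}]
For every $q\ge6$ and $\eps>0$, a one-pass algorithm with $O_{q,\eps}(\log n)$ bits $(\rho_q-\eps)$-approximates Max-2AND$_q$, where
$$
\rho_q:=\frac{4q-3}{8(q-1)^2+9}>\frac1{2(q-1)}.
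$$
In contrast, any sketch with ratio $\frac1{2(q-1)}+\eps$ uses $\Omega(\sqrt n)$ bits.
\end{theorem}

The two ratios are close, but for gap problems the difference is large. The streaming algorithm distinguishes value at least $0.49$ from value at most $0.04$ for every $q$. For large $q$, an $o(\sqrt n)$-space sketch cannot distinguish value at least $0.49$ from value at most $1/q$. Table~\ref{tab:results} lists the thresholds.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|lll|}
\hline
Problem & Sketching & Streaming, previously & Streaming, this paper\\
\hline
Max-3AND & $2/9$ & between $2/9$ and $\approx0.236$ & $2/9$\\
Max-$k$AND & $\alpha'_k$ or $2\alpha'_{k+1}$ & $4/9$ for $k=2$; open in general & same as sketching\\
Transitive $f$ & $\alpha(f)$ & special cases & $\alpha(f)$\\
Monarchy, $k\ge5$ & $1/2$ & conjectured to be $1/2$ & $1/2$\\
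Max-2AND$_q$, $q\ge6$ & at most $\frac1{2(q-1)}$ & no separation known & at least $\rho_q$\\
\hline
\end{tabular}
\caption{Approximation thresholds in $o(\sqrt n)$ space. Streams are insertion-only, adversarially ordered, and read once.}
\label{tab:results}
\end{table}

\subsection{Related Work}

\noindent{\bf Streaming CSPs below $\sqrt n$ Space.\ }
Kapralov, Khanna, and Sudan~\cite{KKS15} proved that Max-Cut is approximation resistant in this regime, by a hybrid argument over random matchings. Algorithms based on the biases of variables were introduced in~\cite{GVV17}, and~\cite{CGV20} found the exact thresholds of Boolean predicates on two literals. The general theory is due to~\cite{CGSV21,CGSV24}, and explicit sketching thresholds were computed in~\cite{BHP22,CGS22a}. Storing early constraints and tracking their variables is known to beat sketching when the stream is randomly ordered~\cite{SSSV23}. Our separation holds for every order.

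\head{More Space or More Passes.}
Linear-space lower bounds appear in~\cite{KK19,CGS22b,STV26}. The ratio of the basic linear program is attainable in one pass and $n^{1-\Omega_\eps(1)}$ space~\cite{ABF26}, and beating it with $p$ passes requires $\Omega(\sqrt n/p)$ space~\cite{FMW25,FMW26}. These lower bounds do not reach the sketching threshold in general. For Max-3AND, the linear program has ratio at least $1/4$~\cite{Tre98}.

\head{Equal-Sum Gadgets.}
A similar device appears in Zhang's lower bound for cosine density moments~\cite{Zha26}. There, a bit is encoded by one of two insertion-only multisets with the same vector sum. Exchanging them leaves the rest of the instance unaffected and changes the objective by a finite difference. Zhang suggests this as a general principle for insertion-only streams, and our gadgets for CSPs have an analogous property. The exchange we use is the standard switch on contingency tables, and is closely related to the polarization step of~\cite{CGSV24}.

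\section{Technical Overview}
\label{sec:overview}

The algorithm and the lower bounds turn on the same question: what do the later occurrences of a variable reveal about an earlier one? It is convenient to read the occurrences of a variable \emph{backwards}, starting from the end of the stream.

\subsection{Using Later Occurrences}

In the instances of Max-2AND$_q$ that are hard for sketches, half of the literals of a variable name one value, and the rest are spread evenly over the other values. Call an occurrence a \emph{record} if its value is the unique most frequent one from that point on. When $q$ is large, records nearly coincide with occurrences of the dominant value, whatever the order. An algorithm can sample a constraint and test whether both of its literals are records. This gives it joint information about two variables, which a small sketch does not have.

\subsection{Hiding Later Occurrences}

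\noindent{\bf Equal-Sum Switches.\ }
Our hard streams consist of blocks, and each block is a matching of variables into constraints. Every variable has a hidden label. Take two constraints of one block and exchange their $i$-th variables. The sum of their incidence vectors does not change, while the number of satisfied constraints changes by a mixed second difference of $f$. Suppose that, in each position, the two variables involved play the same roles in all later blocks. Then the rest of the stream can be generated without knowing which is which. We show that detecting many such switches is as hard as Boolean Hidden Matching.

We may therefore correlate the hidden bits within a constraint as we please, provided that we preserve the mean of each bit \emph{conditioned on the later occurrences}.

\head{Alternating Runs.}
For Max-3AND, this leaves two requirements that seem to conflict. Each literal must be true with probability $2/3$, even given all later occurrences of its variable. Also, two thirds of the literals of a typical variable must be true, since otherwise an assignment could exploit the differences between variables.

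Both can be met if the degrees vary over many scales. Read backwards, a variable has $2$ literals of one sign, then $4$ of the other sign, then $8$ of the first sign, and so on. It stops after each run with probability $1/2$, and its hidden bit is the sign of the run at which it stops. The current run then agrees with the hidden bit with probability
$$
\tfrac12+\tfrac18+\tfrac1{32}+\cdots=\tfrac23 .
$$
The same series gives the fraction of true literals of a variable with many runs, because its last run holds half of its occurrences. Every scale contributes the same expected number of occurrences, so truncating after $J$ runs costs only $O(1/J)$.

For bias $\mu$, the growth factor $2$ becomes $(1+\mu)/(1-\mu)$. We may also append a run that discloses the hidden bit. This run comes first in the stream, so it is never among the later occurrences of another run. Monarchy needs this extra freedom.

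\head{Random Time Scales.}
The occurrences must still be placed in a common order. If the $j$-th runs of all variables were simultaneous, an assignment that depends on the number of runs of a variable could satisfy too many constraints. We give each variable a random starting time and a random dyadic scale for the gaps between its occurrences. A short Fourier argument shows that, at a typical time, any assignment then acts like one that depends only on the hidden bits.

\head{Discussion.}
In~\cite{Zha26}, a gadget interacts with the rest of the instance through one vector sum. Here there is one sum for each combination of later occurrences, and the two gadgets must agree on all of them. The alternating runs make these sums agree, and the random time scales preserve the value of the instance. Heavy tails of St.~Petersburg type are a familiar device, as are random dyadic scales (see, e.g.,~\cite{Dru13}). We prove the forms we need from scratch.

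\section{Preliminaries}
\label{sec:prelim}

\noindent{\bf Computation Model and Problem Setup.\ }
An instance $\Psi$ is a sequence of $m\le\operatorname{poly}(n)$ constraints, each on distinct variables. Its value $\val(\Psi)$ is the largest fraction of constraints that one assignment satisfies. In Max-CSP$(f)$, a constraint consists of variables $v_1,\ldots,v_k$ and signs $\sigma\in\{\pm1\}^k$, and an assignment $x$ satisfies it if $f(\sigma_1x_{v_1},\ldots,\sigma_kx_{v_k})=1$.

The \emph{$(\gamma,\beta)$-gap problem} is to accept when $\val(\Psi)\ge\gamma$ and reject when $\val(\Psi)\le\beta$. An \emph{$\alpha$-approximation} is a number in $[\alpha\val(\Psi),\val(\Psi)]$. It solves the gap problem whenever $\alpha\gamma>\beta$. Algorithms make one pass and must succeed with probability $2/3$.

\head{Conventions.}
Space is measured in bits. Hidden constants may depend on everything except the instance and $n$. We identify $f$ with its multilinear extension to $[-1,1]^k$, which takes values in $[0,1]$ and is $\frac12$-Lipschitz in each coordinate. For a distribution $D$ on $\{\pm1\}^k$, let
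$$
\gamma(D):=\E_{z\sim D}f(z),\qquad \beta(D):=\max_{\rho\in[-1,1]}\E_{z\sim D}f(\rho z).
$$
A pair $(D_\yes,D_\no)$ is \emph{matched} if the two distributions have the same mean vector. The threshold $\alpha(f)$ is the infimum of $\beta(D_\no)/\gamma(D_\yes)$ over matched pairs.

\head{Sketching.}
We quote two results. The first is used only to show that our lower bounds are tight, and the second only in Section~\ref{sec:sketch}.

\begin{lemma}[\cite{CGSV21}]
\label{lem:boolean}
Let $\beta<\gamma$. If no matched pair has $\gamma(D_\yes)\ge\gamma$ and $\beta(D_\no)\le\beta$, then the $(\gamma,\beta)$-gap problem for Max-CSP$(f)$ has a linear sketch of $O(\log n)$ bits. For every $\eps>0$, so does the problem of $(\alpha(f)-\eps)$-approximation.
\end{lemma}

\begin{lemma}[\cite{CGSV24}]
\label{lem:general}
Let $\mathcal F$ be a family of predicates $[q]^k\to\{0,1\}$, and let $\beta<\gamma$. Let $D_\yes,D_\no$ be distributions on pairs $(g,z)\in\mathcal F\times[q]^k$ that give $(g,z_i)$ the same law for each $i$. Suppose that $\E_{D_\yes}g(z)\ge\gamma$. Suppose also that $\E_{D_\no}g(y)\le\beta$ for all distributions $P_1,\ldots,P_q$ on $[q]$, where the $y_i\sim P_{z_i}$ are drawn independently. Then for all small $\eps>0$, every sketch for the $(\gamma-\eps,\beta+\eps)$-gap problem with constraints from $\mathcal F$ uses $\Omega(\sqrt n)$ bits.
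\end{lemma}

\head{Communication Complexity.}
In Boolean Hidden Matching, $\mathrm{BHM}_r$, the size $r$ is a multiple of $4$. Alice holds $X\in\{0,1\}^r$. Bob holds a perfect matching on $[r]$ and a bit $W_e$ for each of its edges. They are promised that $X_j\oplus X_{j'}\oplus W_e$ is the same for all edges $e=\{j,j'\}$, and Bob must output this bit.

\begin{lemma}[\cite{VY11}, building on~\cite{GKK08}]
\label{lem:bhm}
A public-coin one-way protocol that solves $\mathrm{BHM}_r$ with probability $2/3$ sends $\Omega(\sqrt r)$ bits.
\end{lemma}

\head{Roadmap.}
Section~\ref{sec:separation} proves the separation. Section~\ref{sec:pairs} states the hardness criterion and applies it to transitive predicates and monarchy. Section~\ref{sec:lb} proves the criterion.

\section{Max-2AND over Larger Alphabets}
\label{sec:separation}

\subsection{The Algorithm}

For a vector $y\in\Z^q$, let $\max_1(y)\ge\max_2(y)$ be its two largest entries. For a variable $v$, let $d_v\in\Z^q$ count the occurrences of each literal $x_v=a$. An occurrence of $x_v=a$ is a \emph{record} if, in the suffix of the stream that begins with it, this literal is strictly more frequent than every other literal of $v$. Let $F$ be the fraction of constraints in which both occurrences are records, and define
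$$
B_l:=\frac1m\sum_v{\max}_l(d_v)\quad(l=1,2),\qquad U:=\min\{B_1/2,\ F+B_2\}.
$$

\begin{lemma}
\label{lem:U}
Every instance satisfies $\val(\Psi)\le U\le\frac15(2+9\val(\Psi))$ and $\val(\Psi)\ge\rho_qU$.
\end{lemma}

\begin{proof}
Let $a_v\ne a_v'$ be values that attain $\max_1(d_v)$ and $\max_2(d_v)$. Reading backwards, an occurrence of $v$ is a record exactly when it raises the largest count of $v$. So $v$ has $\max_1(d_v)$ records. An occurrence of $x_v=a_v$ is a record once its count exceeds $\max_2(d_v)$. It follows that
\begin{enumerate}
\item[(a)] for each value $a$, at most $\max_2(d_v)$ occurrences of $x_v=a$ are not records;
\item[(b)] at most $\max_2(d_v)$ records of $v$ have a value other than $a_v$.
\end{enumerate}
By (a), no assignment satisfies more than an $F+B_2$ fraction of the constraints. An assignment makes at most $B_1m$ literal occurrences true, and each satisfied constraint needs two. Hence $\val(\Psi)\le U$.

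By (b), the assignment $(a_v)_v$ gives $\val(\Psi)\ge F-B_2$. At least $(B_1+B_2-1)m$ constraints use a value from $\{a_v,a'_v\}$ at both of their variables. Choosing each $x_v$ uniformly from this set gives $\val(\Psi)\ge(B_1+B_2-1)/4$. Therefore
\begin{equation}
\label{eq:U1}
5U\le 2B_1+F+B_2\le \val(\Psi)+2(B_1+B_2)\le 2+9\val(\Psi).
\end{equation}

Finally, let $Q:=\frac1{2(q-1)}$. Set $x_v=a_v$ with probability $1/2$, and give each other value probability $Q$. A constraint with $j\in\{0,1,2\}$ literals of the form $x_v=a_v$ is satisfied with probability $2^{-j}Q^{2-j}\ge Q^2+jQ(\frac12-Q)$. The average of $j$ is $B_1\ge2U$, so
\begin{equation}
\label{eq:U2}
\val(\Psi)\ge Q^2+Q(1-2Q)U.
\end{equation}
Combining twice \eqref{eq:U2} with $Q^2$ times \eqref{eq:U1} gives $(2+9Q^2)\val(\Psi)\ge Q(2+Q)U$. This is the last claim, since $\rho_q=Q(2+Q)/(2+9Q^2)$.
\end{proof}

Note that $\rho_q>Q$ exactly when $Q<1/9$, that is, when $q\ge6$. Algorithm~\ref{alg:sample} estimates the three statistics by the sample-and-count method of~\cite{AMS99}.

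\begin{algorithm}[t]
\caption{One sample for $(B_1,B_2,F)$}
\label{alg:sample}
\DontPrintSemicolon
\KwIn{A stream $C_1,\ldots,C_m$ of Max-2AND$_q$ constraints}
\ForEach{incoming $C_t$}{
With probability $1/t$, store $C_t=(x_{v_1}=a_1)\wedge(x_{v_2}=a_2)$ and reset $y_1,y_2\gets\mathbf 0\in\Z^q$\;
For each literal $x_{v_i}=a$ of $C_t$ on a stored variable, increment $y_i(a)$\;
}
For $i=1,2$, let $y_i'$ be $y_i$ with entry $a_i$ decreased by one\;
For $i,l\in\{1,2\}$, set $g_{i,l}\gets\max_l(y_i)-\max_l(y'_i)$\;
\KwRet{$(g_{1,1}+g_{2,1},\ g_{1,2}+g_{2,2},\ g_{1,1}g_{2,1})$}
\end{algorithm}

\begin{theorem}
\label{thm:algorithm}
One pass and $O(q\eps^{-2}\log n)$ bits suffice to estimate $U$ within $\pm\eps$. Consequently, $O(\log n)$ bits suffice to $(\rho_q-\eps)$-approximate Max-2AND$_q$, and to solve its $(\gamma,\beta)$-gap problem whenever $5\gamma>2+9\beta$.
\end{theorem}

\begin{proof}
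The constraint stored at the end is uniformly random. Each $g_{i,l}$ is $0$ or $1$, and $g_{i,1}$ indicates a record. Summed over the occurrences of a variable $v$, the increments of $\max_l$ telescope to $\max_l(d_v)$. The output therefore has mean $(B_1,B_2,F)$, and by Chebyshev's inequality, averaging $O(\eps^{-2})$ copies gives the estimate of $U$.

The gap problem is now solved by Lemma~\ref{lem:U}. For the approximation, compute an estimate $\widehat U$ with error $\eps':=\eps/(2q^2)$ and output $\rho_q(\widehat U-\eps')$. This is at most $\val(\Psi)$. It is at least $(\rho_q-\eps)\val(\Psi)$, because $\val(\Psi)\ge q^{-2}$.
\end{proof}

\subsection{The Sketching Lower Bound}
\label{sec:sketch}

\begin{theorem}
\label{thm:sketch}
For all small $\eps>0$, every sketch for the $(\frac12-\eps,\frac1{4(q-1)}+\eps)$-gap problem of Max-2AND$_q$ uses $\Omega(\sqrt n)$ bits. So does every sketch with ratio $\frac1{2(q-1)}+\eps$.
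\end{theorem}

\begin{proof}
We apply Lemma~\ref{lem:general}. Let $g$ be the indicator of a uniformly random $(a_1,a_2)\in[q]^2$. Each $z_i$ will be either \emph{right}, meaning equal to $a_i$, or \emph{wrong}, meaning uniform on $[q]\setminus\{a_i\}$. Under $D_\yes$, both are right or both are wrong, with probability $1/2$ each. Under $D_\no$, a uniformly chosen one is right and the other is wrong. The laws of $(g,z_i)$ agree, and $\E_{D_\yes}g(z)=1/2$. Given $P_1,\ldots,P_q$, let $p:=\frac1q\sum_aP_a(a)$. Then $\E_{D_\no}g(y)=p\cdot\frac{1-p}{q-1}\le\frac1{4(q-1)}$.
\end{proof}

\section{Boolean Predicates and Two-Level Pairs}
\label{sec:pairs}

A pair $(D_\yes,D_\no)$ of distributions on $\{\pm1\}^k$ is \emph{two-level} if there are $\mu\in[0,1]$ and finite convex decompositions
$$
D_\yes=\sum_cw_cD^c_\yes,\qquad D_\no=\sum_cw_cD^c_\no
$$
in which, for every $c$, the distributions $D_\yes^c$ and $D_\no^c$ have a common mean vector $\mu^c\in\{\pm\mu,\pm1\}^k$.

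A padded one-wise pair consists of two distributions with mean zero, each mixed in the same proportion with one common distribution. Splitting the common part into point masses shows that such a pair is two-level with $\mu=0$.

\begin{theorem}
\label{thm:main}
Let $(D_\yes,D_\no)$ be two-level, and let $\beta(D_\no)<\beta<\gamma<\gamma(D_\yes)$. Every one-pass streaming algorithm for the $(\gamma,\beta)$-gap problem of Max-CSP$(f)$ uses $\Omega(\sqrt n)$ bits. This holds even if every variable occurs in $O(1)$ constraints.
\end{theorem}

We first derive the two applications.

\subsection{Transitive Predicates}

\begin{theorem}
\label{thm:symmetric}
Let $f$ be nonconstant and transitive. Then the conclusion of Theorem~\ref{thm:main} holds for every matched pair. In particular, for every $\eps>0$, a one-pass $(\alpha(f)+\eps)$-approximation of Max-CSP$(f)$ requires $\Omega(\sqrt n)$ bits.
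\end{theorem}

\begin{proof}
Average both distributions over the symmetry group of $f$. This preserves $\E f(\rho z)$ for every $\rho$, and so it preserves $\gamma(D_\yes)$ and $\beta(D_\no)$. By transitivity, all coordinates of the common mean vector are now equal. The pair is therefore two-level, with a single component. For the last statement, take a matched pair with $\beta(D_\no)/\gamma(D_\yes)<\alpha(f)+\eps$, and choose $\beta$ and $\gamma$ close to $\beta(D_\no)$ and $\gamma(D_\yes)$.
\end{proof}

Together with Lemma~\ref{lem:boolean}, this shows that streaming and sketching have the same boundary between easy and hard gap problems for transitive $f$.

For Max-3AND, let $D_\yes$ give mass $2/3$ to $(1,1,1)$ and mass $1/3$ to $(-1,-1,-1)$, and let $D_\no$ be uniform on the strings with exactly one $-1$. This is the pair of~\cite{BHP22}. All means equal $1/3$, and
$$
\gamma(D_\yes)=\frac23,\qquad \beta(D_\no)=\max_{\rho\in[-1,1]}\frac{(1+\rho)^2(1-\rho)}8=\frac4{27},
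$$
so the ratio is $2/9$.

\subsection{Monarchy}

Write $k=r+1$, and call $z_0$ the monarch and $z_1,\ldots,z_r$ the citizens. The monarchy predicate $f$ accepts if all citizens are $+1$, or if the monarch and at least one citizen are $+1$.

\begin{theorem}
\label{thm:monarchy}
For $k\ge5$ and $\eps\in(0,1/4)$, every one-pass streaming algorithm for the $(1-\eps,\frac12+\eps)$-gap problem of Max-$k$Monarchy uses $\Omega(\sqrt n)$ bits.
\end{theorem}

\begin{proof}
Let $\mu:=1/(2^{r-1}-r)$. Since $r\ge4$, we have $\mu\le1/4$ and $(r-1)\mu\le3/4$. By Theorem~\ref{thm:main}, it suffices to find two distributions with mean vector $(-\mu,\mu,\ldots,\mu,1)$ such that $\gamma(D_\yes)=1$ and $\beta(D_\no)=1/2$.

Let $D_\yes$ be the law of $(-s,s,\ldots,s,1)$, where $s$ is a random sign with mean $\mu$. Both outcomes satisfy $f$.

To define $D_\no$, set $\kappa:=(1+(r-1)\mu)/r$ and $\ell(z):=-\mu z_0+\kappa\sum_{i\ge1}z_i$. Write $\E_0$ for the expectation over a uniform $z$. Then
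$$
(\E_0|\ell|)^2\le\mu^2+r\kappa^2\le\tfrac1{16}+\tfrac{49}{64}<1.
$$
Let $D$ put mass $2^{-k}(|\ell(z)|+\ell(z))$ on each $z$. Split the remaining mass $1-\E_0|\ell|$ equally between $z^*$ and $-z^*$, where $z^*$ is any string whose citizens are not unanimous. For every odd function $g$, we have $\E_Dg=\E_0[g\ell]$. In particular, under $D$ the monarch has mean $-\mu$ and each citizen has mean $\kappa$.

With $A_\pm:=\prod_{i\ge1}\frac{1\pm z_i}2$, we have $2f-1=z_0(1-A_+-A_-)+A_+-A_-$. This function is odd, and its linear part is $(1-2^{1-r})z_0+2^{1-r}\sum_{i\ge1}z_i$. Hence, for every $\rho$,
$$
\E_D[2f(\rho z)-1]=\rho\,2^{1-r}\bigl(r\kappa-(2^{r-1}-1)\mu\bigr)=\rho\,2^{1-r}\bigl(1-(2^{r-1}-r)\mu\bigr)=0.
$$
Thus $\beta(D)=1/2$.

If all citizens are $-1$, then $\ell(z)\le\mu-r\kappa<0$, and so $D(z)=0$. We may therefore define $D_\no$ as follows: draw $z\sim D$, and permute the citizens by a uniformly random permutation among those that place a $+1$ last. Since $f$ is symmetric in the citizens, $\beta(D_\no)=1/2$. The last citizen has mean $1$, and each of the others has mean $(r\kappa-1)/(r-1)=\mu$.
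\end{proof}

\section{Two-Level Pairs: The Streaming Lower Bound}
\label{sec:lb}

This section proves Theorem~\ref{thm:main}. We construct the occurrence sequence of a single variable and then place it in time. From these we assemble a finite layout with two equal-sum couplings. We bound the values of the couplings, and finally reduce from $\mathrm{BHM}$.

\subsection{Notation and Parameters}

We may assume that all weights $w_c$ are positive. Since $\gamma(D_\no)\le\beta(D_\no)<\gamma(D_\yes)$, the two distributions differ. So $\mu<1$, and some $\mu^c_i$ has absolute value $\mu$.

We may also assume that $\mu>0$ and that all data are rational. To see this, choose a rational $\mu'\in(\mu,1)$ close to $\mu$. In each component, overwrite each coordinate of mean $\pm\mu$ by $\pm1$ with probability $(\mu'-\mu)/(1-\mu)$, using $+1$ if $\mu=0$. This changes its mean to $\pm\mu'$. The distributions with a given rational mean vector form a rational polytope, so we can move each component to a nearby rational one. We then do the same for the weights. Small enough changes preserve the strict inequalities of the theorem.

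\begin{itemize}
\item Fix $\eps\in(0,1)$ with $\beta(D_\no)+4\eps\le\beta$ and $\gamma\le\gamma(D_\yes)-2\eps$, and let $\delta:=\eps^2/(16k^2)$.
\item A \emph{port} is a triple $\omega=(c,\sigma,i)$ consisting of a component, a sign pattern $\sigma\in\{\pm1\}^k$, and a position $i\in[k]$. A \emph{random port} equals $(c,\sigma,i)$ with probability $w_c2^{-k}/k$.
\item The \emph{forecast} of a port is $y(\omega):=\sigma_i\mu^c_i$. It will be the mean of the hidden bit of a variable that uses this port.
\item $\nu$ is the law of the forecast of a random port. For some rational $\eta\in(0,1]$, it gives mass $\eta/2$ to each of $\pm\mu$ and mass $(1-\eta)/2$ to each of $\pm1$.
\item For $x\in\{\pm1\}$, let $\nu_x(y):=(1+xy)\nu(y)$. This is a probability distribution because $\nu$ is symmetric.
\end{itemize}

\subsection{Calibrated Words}

A \emph{word} $u$ is a nonempty sequence $u_1,\ldots,u_{|u|}$ of symbols from the support of $\nu$, together with a hidden bit $x_u\in\{\pm1\}$. The symbols are the forecasts of the occurrences of one variable, read backwards. Let $n_u(y)$ be the number of symbols of $u$ that equal $y$.

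\begin{lemma}
\label{lem:words}
There is a finite nonempty multiset $\W$ of words, of total length $\Lambda$, with the following properties.
\begin{enumerate}
\item[(i)] For every nonempty sequence $y_1,\ldots,y_j$ that begins some word, the mean of $x_u$ over the words that begin with it is $y_j$.
\item[(ii)] For all $x$ and $y$, exactly $\Lambda\nu_x(y)/2$ pairs $(u,j)$ have $x_u=x$ and $u_j=y$.
\item[(iii)] $\sum_{u}\sum_y\bigl|\,n_u(y)-|u|\,\nu_{x_u}(y)\bigr|\le\delta\Lambda$.
\item[(iv)] $|\W|\le\delta\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The properties are invariant under scaling all multiplicities, so rational multiplicities suffice. Let $\theta:=(1-\mu)/(1+\mu)$, let $J$ be a large integer, and let $\ell_j:=\lambda\theta^{-j}$. Here $\lambda$ is a positive integer chosen so that all run lengths below are integers.

For each bit $x$ and each \emph{height} $h\in[J+1]$, form a word with hidden bit $x$ as follows. For $j=1,\ldots,\min\{h,J\}$, its $j$-th run consists of $\ell_j$ copies of $(-1)^{h-j}x\mu$. These runs are followed by enough copies of the symbol $x$ to make up a $1-\eta$ fraction of the word. Give this word multiplicity $\theta^h$ if $h<J$, and $\theta^h/(1-\theta^2)$ if $h\in\{J,J+1\}$. Then, for every $j\le J+1$, the multiplicities of the heights $j,j+2,j+4,\ldots$ sum to $\theta^j/(1-\theta^2)$.

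\emph{Property (i).} If $y_j=\pm1$, then $x_u=y_j$. Otherwise, the sequence ends in some run $j'\le J$, with a symbol $s\mu$ for a sign $s$. The words that begin with it are those with $h\ge j'$ and $x=(-1)^{h-j'}s$. The multiplicities of $x=s$ and $x=-s$ are thus in the ratio $1:\theta$, and the mean of $x$ is $s(1-\theta)/(1+\theta)=s\mu$.

\emph{Property (ii).} The multiset is invariant under negation, and an $\eta$ fraction of the symbols of each word are $\pm\mu$. So the symbol $y$ occurs $\Lambda\nu(y)$ times. By (i), a $(1+xy)/2$ fraction of these occurrences have hidden bit $x$.

\emph{Properties (iii) and (iv).} The term of $u$ in (iii) equals
$$
(1+\mu)\,\bigl|\theta\,n_u(x_u\mu)-n_u(-x_u\mu)\bigr|.
$$
For $h\le J$, the two counts are $\ell_h+\ell_{h-2}+\cdots$ and $\ell_{h-1}+\ell_{h-3}+\cdots$, with positive indices only. Since $\theta\ell_j=\ell_{j-1}$, the absolute value is $0$ or $\ell_0=\lambda$. For $h=J+1$, it is at most $\sum_{j=1}^J\ell_j\le\lambda\theta^{-J}/(1-\theta)$. Hence the sum in (iii) is at most $C\lambda$, and $|\W|\le C$, where $C$ depends only on $\mu$. On the other hand,
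$$
\Lambda\ge2\sum_{h=1}^J\theta^h\ell_h=2J\lambda.
$$
Taking $J\ge C/\delta$ completes the proof.
\end{proof}

\subsection{Random Schedules}

Let $\Delta\ge2$ bound the lengths of the words, and set $S:=\Delta(2\Delta+13)$ and $L:=\Delta2^S$. To draw a \emph{gap sequence}, pick a uniform $a\in[S]$, and then pick independent uniform $g_1,\ldots,g_{\Delta-1}\in[2^a]$. For $0<e<\Delta$, define operators on $\ell_2(\Z)$ by
$$
(K_{\pm e}\psi)(t):=\E\,\psi\bigl(t\pm(g_1+\cdots+g_e)\bigr).
$$
Each has norm at most $1$. The random scale makes them nearly equal.

\begin{lemma}
\label{lem:scales}
For $0<|e|<\Delta$, we have $\|K_e-K_1\|\le1/\Delta$.
\end{lemma}

\begin{proof}
Fix a frequency $\xi\in[-\pi,\pi]\setminus\{0\}$, and let $\chi_a:=2^{-a}\sum_{g=1}^{2^a}\exp(\mathrm ig\xi)$. Then
$$
|\chi_a|\le1,\qquad|\chi_a-1|\le2^a|\xi|,\qquad|\chi_a|\le\frac{\pi}{2^a|\xi|}.
$$
The Fourier multiplier of $K_e$ is the average over $a$ of $\chi_a^{e}$ if $e>0$, and of $\overline{\chi_a}^{\,|e|}$ if $e<0$. Its $a$-th term differs from $\chi_a$ by at most $\min\{\Delta2^a|\xi|,\ 2\pi/(2^a|\xi|)\}$. Use the first bound when $2^a|\xi|\le1$, and the second otherwise. The two geometric series sum to at most $2\Delta+4\pi\le S/\Delta$. The lemma follows from Plancherel's theorem.
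\end{proof}

A \emph{schedule} of a word $u$ gives each position $j$ a time $t_j\in\Z$ and a port $\omega_j$. We put a measure $\mathfrak m_u$ on schedules. It is the product of
\begin{itemize}
\item the counting measure on $t_1$;
\item the law of the gap sequence, where $t_{j+1}:=t_j+g_j$;
\item for each $j$, the law of a random port $\omega_j$ conditioned on $y(\omega_j)=u_j$.
\end{itemize}
By translation invariance, placing the counting measure on any other $t_j$ gives the same measure.

The next lemma says that a bounded function of the schedule has nearly the same conditional mean for most positions and ports.

\begin{lemma}
\label{lem:averaging}
Let $p$ map the schedules of $u$ to $[-1,1]$, and suppose that it vanishes unless $-L<t_1\le L$. Let $P_{u,j}(t,\omega)$ be the mean of $p$ given $t_j=t$ and $\omega_j=\omega$. Then there is a function $\bar P_u:\Z\to[-1,1]$ such that
$$
\sum_{j=1}^{|u|}\sum_{t\in\Z}\E_{\omega_j}\bigl(P_{u,j}(t,\omega_j)-\bar P_u(t)\bigr)^2\le6L.
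$$
\end{lemma}

\begin{proof}
Let $\bar P_u(t):=\frac1{|u|}\sum_j\E_{\omega_j}P_{u,j}(t,\omega_j)$, and let $X$ be the sum to be bounded. Put $\phi_j:=P_{u,j}-\bar P_u$ and $\psi_j(t):=\E_{\omega_j}\phi_j(t,\omega_j)$. These functions have finite support, and
$$
\sum_j\psi_j=0,\qquad\sum_j\|\psi_j\|^2\le X.
$$
Let $\Phi:=\sum_j\phi_j(t_j,\omega_j)$. Since $\sum_j\psi_j=0$,
\begin{equation}
\label{eq:dual}
X=\sum_j\sum_t\E_{\omega_j}[\phi_jP_{u,j}]=\int p\,\Phi\,d\mathfrak m_u\le\sqrt{2L}\,\Bigl(\int\Phi^2\,d\mathfrak m_u\Bigr)^{1/2}.
\end{equation}
The ports are independent of each other and of the times. Using $\sum_j\psi_j=0$ again, and then Lemma~\ref{lem:scales}, we get
\begin{align*}
\int\Phi^2\,d\mathfrak m_u
&=X+\sum_{j\ne j'}\langle\psi_j,K_{j'-j}\psi_{j'}\rangle\\
&=X-\sum_j\langle\psi_j,K_1\psi_j\rangle+\sum_{j\ne j'}\langle\psi_j,(K_{j'-j}-K_1)\psi_{j'}\rangle\\
&\le2X+\frac1\Delta\Bigl(\sum_j\|\psi_j\|\Bigr)^2\le3X.
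\end{align*}
Substituting into \eqref{eq:dual} gives $X\le6L$.
\end{proof}

\subsection{The Layout and Its Equal-Sum Couplings}

Let $M$ be a common denominator of the measures of all schedules. For each $u\in\W$ and each schedule with $-L<t_1\le L$, create $M\cdot\mathfrak m_u(\text{schedule})$ \emph{prototypes}. A prototype $v$ carries this word and schedule, and the bit $x_v:=x_u$. The set $V$ of prototypes has size $2LM|\W|$.

There is one \emph{block} $b=(t,c,\sigma)$ for each $t\in[L]$, each component $c$, and each $\sigma\in\{\pm1\}^k$. We order the blocks by \emph{decreasing} $t$, breaking ties arbitrarily. This is the order of the stream, and ``earlier'' and ``later'' refer to it.

For $i\in[k]$, let $V_{b,i}$ be the set of prototypes that have $t_j=t$ and $\omega_j=(c,\sigma,i)$ for some $j$. Positions whose time lies outside $[L]$ are not used. The times in a schedule are distinct, so all the sets $V_{b,i}$ with the same $t$ are disjoint.

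Let $\omega=(c,\sigma,i)$ and $y=y(\omega)$. If $t_j\in[L]$, then $-L<t_1\le L$ holds automatically. So each of the $\Lambda\nu(y)$ pairs $(u,j)$ with $u_j=y$ contributes $M\,\Pr[\omega]/\nu(y)$ prototypes to $V_{b,i}$. The size of this set is therefore
$$
d_b:=M\Lambda w_c2^{-k}/k,
$$
which does not depend on $i$. Let $m_0:=\sum_bd_b=LM\Lambda/k$. Lemma~\ref{lem:words}(iv) gives
\begin{equation}
\label{eq:density}
|V|\le2k\delta\,m_0=\frac{\eps^2m_0}{8k}.
\end{equation}

Partition each $V_{b,i}$ into \emph{cells}. Two prototypes share a cell if they belong to exactly the same sets $V_{b',i'}$ with $b'$ later than $b$. A \emph{box} of $b$ is a product $U_1\times\cdots\times U_k$ of cells $U_i\subseteq V_{b,i}$.

\begin{lemma}
\label{lem:cells}
For $b=(t,c,\sigma)$, the mean of $x_v$ over any cell of $V_{b,i}$ is $\sigma_i\mu^c_i$.
\end{lemma}

\begin{proof}
Classify the prototypes in $V_{b,i}$ by the index $j$ with $t_j=t$, and by their first $j$ symbols, times, and ports. The later blocks that contain a prototype correspond to positions before $j$, so each cell is a union of classes. The measure of the first $j$ times and ports depends on the word only through its first $j$ symbols. Hence all words that begin with these symbols contribute equally many prototypes to the class. By Lemma~\ref{lem:words}(i), the mean over the class is its $j$-th symbol, which is $\sigma_i\mu_i^c$.
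\end{proof}

We define three distributions on $V_{b,1}\times\cdots\times V_{b,k}$. The first, $\pi^0_b$, is uniform. For $*\in\{\yes,\no\}$, the coupling $\pi^*_b$ first draws $z\sim D^c_*$. It then draws each $v_i$ independently and uniformly from $\{v\in V_{b,i}:x_v=\sigma_iz_i\}$. By Lemma~\ref{lem:cells}, these sets are nonempty whenever they are needed.

Let $e_v\in\mathbb R^V$ be the standard basis vector of $v$. The next lemma is the equal-sum property.

\begin{lemma}
\label{lem:equal}
For every box $U$ of $b$, the vector $\sum_{\bv\in U}\pi(\bv)\,(e_{v_1}+\cdots+e_{v_k})$ is the same for all $\pi\in\{\pi^0_b,\pi^\yes_b,\pi^\no_b\}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cells}, the cell and the bit of a uniform element of $V_{b,i}$ are independent, and the bit has the law of $\sigma_iz_i$. So under $\pi^*_b$, each $v_i$ is uniform. Moreover, given $z$ and $v_i$, the other coordinates $v_l$ fall in their cells $U_l$ independently, with probabilities $|U_l|/d_b$. The coefficient of $e_v$ for $v\in U_i$ is therefore $d_b^{-1}\prod_{l\ne i}(|U_l|/d_b)$, as it is under $\pi_b^0$.
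\end{proof}

\subsection{Value Bounds}

For $p\in[-1,1]^V$ and $*\in\{\yes,\no\}$, define
$$
\val_*(p):=\sum_{b=(t,c,\sigma)}\frac{d_b}{m_0}\,\E_{\bv\sim\pi^*_b}f(\sigma_1p_{v_1},\ldots,\sigma_kp_{v_k}).
$$

\begin{lemma}
\label{lem:value}
We have $\val_\yes((x_v)_{v\in V})=\gamma(D_\yes)$, and $\val_\no(p)\le\beta(D_\no)+\eps$ for every $p$.
\end{lemma}

\begin{proof}
A block drawn with probability $d_b/m_0$ has independent coordinates: $t$ and $\sigma$ are uniform, and $c$ has probability $w_c$. The first claim follows because $\sigma_ix_{v_i}=z_i$.

For the second claim, fix $p$. For $\omega=(c,\sigma,i)$, let $P(t,\omega,x)$ be the mean of $p_v$ over the $v\in V_{(t,c,\sigma),i}$ with $x_v=x$. By multilinearity,
\begin{equation}
\label{eq:valno}
\val_\no(p)=\E_{t,c,\sigma}\,\E_{z\sim D^c_\no}\,f\Bigl(\bigl(\sigma_iP(t,(c,\sigma,i),\sigma_iz_i)\bigr)_{i\in[k]}\Bigr).
\end{equation}
For each $u\in\W$, average $p$ over the prototypes of $u$ that share a schedule, and apply Lemma~\ref{lem:averaging}. Then $P(t,\omega,x)$ is the average of $P_{u,j}(t,\omega)$ over the pairs $(u,j)$ with $x_u=x$ and $u_j=y(\omega)$. We approximate it in two steps, by
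$$
P'(t,y,x):=\frac{2}{\Lambda\nu_x(y)}\sum_{u:\,x_u=x}n_u(y)\,\bar P_u(t)
\qquad\text{and}\qquad
Q_x(t):=\frac2\Lambda\sum_{u:\,x_u=x}|u|\,\bar P_u(t).
$$
By Lemma~\ref{lem:words}(ii), both are averages of numbers in $[-1,1]$.

In \eqref{eq:valno}, pick a uniform $i\in[k]$, and put $\omega=(c,\sigma,i)$, $y=y(\omega)$, and $x=\sigma_iz_i$. Then $\omega$ is a random port and $\E[x\mid\omega]=y$. By Lemma~\ref{lem:words}(ii), the pair $(\omega,x)$ has the law of $(\omega_j,x_u)$ for a uniformly random pair $(u,j)$. Jensen's inequality, Lemma~\ref{lem:averaging}, and Lemma~\ref{lem:words}(iv) now give
$$
\E\bigl(P(t,\omega,x)-P'(t,y,x)\bigr)^2\le\frac{6L|\W|}{L\Lambda}\le6\delta.
$$
Since $(y,x)$ has probability $\nu_x(y)/2$, Lemma~\ref{lem:words}(iii) gives
$$
\E\bigl|P'(t,y,x)-Q_x(t)\bigr|\le\frac1\Lambda\sum_u\sum_y\bigl|\,n_u(y)-|u|\,\nu_{x_u}(y)\bigr|\le\delta.
$$
Replacing every $P(t,\omega,x)$ by $Q_x(t)$ therefore changes \eqref{eq:valno} by at most $\frac k2(\sqrt{6\delta}+\delta)\le\eps$.

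After this replacement, fix $t$ and $z$. The signs $\sigma_i$ are independent and uniform, and
$$
\E_{\sigma_i}\bigl[\sigma_iQ_{\sigma_iz_i}(t)\bigr]=\rho_tz_i,\qquad\text{where}\quad\rho_t:=\tfrac12\bigl(Q_{+1}(t)-Q_{-1}(t)\bigr)\in[-1,1].
$$
By multilinearity, the resulting expression equals $\E_t\E_{z\sim D_\no}f(\rho_tz)\le\beta(D_\no)$.
\end{proof}

\subsection{The Hard Input}

The layout is now fixed, and a new parameter $N$ tends to infinity. We take $n=|V|N$ variables. Other values of $n$ are handled by leaving variables unused. Draw a uniformly random \emph{labeling} $\tau:[n]\to V$ that uses each prototype $N$ times.

A \emph{matching} for the block $b=(t,c,\sigma)$ is a set of $d_bN$ disjoint tuples in $\prod_i\tau^{-1}(V_{b,i})$. It adds one constraint with signs $\sigma$ to the stream for each tuple, in lexicographic order. Its \emph{table} $A$ records, for each $\bv\in\prod_iV_{b,i}$, the number of tuples with labels $\bv$. The stream consists of one matching for each block, so every variable occurs at most $\Delta$ times.

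Let $R$ be a common denominator of all the distributions $\pi_b^0,\pi^\yes_b,\pi^\no_b$. Let $r_b=\Theta(N)$ be the largest multiple of $4$ with $r_bR\le(1-\eps)d_bN$. There are three ways to generate a block.
\begin{itemize}
\item A \emph{null} block is a uniformly random matching. The law of its table does not depend on $\tau$.
\item For $*\in\{\yes,\no\}$, a \emph{$*$-block} first draws the table $A$ of a null block. If $A\ge r_bR\,\pi^0_b$ entrywise, it replaces $A$ by
\begin{equation}
\label{eq:plant}
A+r_bR\,(\pi^*_b-\pi^0_b).
\end{equation}
It then draws a uniformly random matching with the resulting table. Such matchings exist, because by Lemma~\ref{lem:equal} each label is still used $N$ times.
\end{itemize}
Blocks are generated independently given $\tau$. In the \emph{$*$-stream}, all blocks are $*$-blocks.

\begin{lemma}
\label{lem:gap}
With probability $1-o(1)$, the $\yes$-stream has value at least $\gamma$ and the $\no$-stream has value at most $\beta$.
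\end{lemma}

\begin{proof}
A null matching can be generated from $k$ independent random orderings, and its table has mean $d_bN\pi^0_b$. By Lemma~\ref{lem:azuma}, with probability $1-o(1)$ the replacement \eqref{eq:plant} takes place in every block. Condition on such tables and on $\tau$. The table of $b$ is then $r_bR\,\pi^*_b$ plus a nonnegative remainder of total $(\eps+o(1))d_bN$.

In the $\yes$-stream, give each variable the bit of its prototype. By Lemma~\ref{lem:value}, this satisfies a fraction at least $\gamma(D_\yes)-\eps-o(1)\ge\gamma$ of the constraints.

For the $\no$-stream, generate each block by listing the label tuples of its table. For each label $v$, fill its $N$ slots by a uniformly random bijection with $\tau^{-1}(v)$. There are $km_0N$ slots in all, and exchanging two of them affects at most two constraints. Fix an assignment, and let $p_v$ be its mean on $\tau^{-1}(v)$. The slots of a tuple have distinct labels, so they are filled independently. The expected satisfied fraction is therefore at most
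$$
\val_\no(p)+\eps+o(1)\le\beta(D_\no)+3\eps.
$$
By Lemma~\ref{lem:azuma} and \eqref{eq:density}, the fraction exceeds its mean by $\eps$ with probability at most $\exp(-\eps^2m_0N/(8k))\le e^{-n}$. A union bound over the $2^n$ assignments finishes the proof.
\end{proof}

\subsection{The Reduction}

Fix a streaming algorithm with $s$ bits of memory, and fix $*\in\{\yes,\no\}$. For a table $A$ of block $b$, consider the stream in which all earlier blocks are $*$-blocks, block $b$ is a uniform matching with table $A$, and all later blocks are null. Let $\acc_b(A)$ be the probability that the algorithm accepts it.

Let $\bv^0$ and $\bv^1$ lie in the same box of $b$, and let $i\in[k]$. A \emph{switch of size $r$} removes $r$ copies of each of $\bv^0$ and $\bv^1$ from a table. It then adds $r$ copies of each of the two tuples obtained by exchanging their $i$-th coordinates.

\begin{lemma}
\label{lem:switch}
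If $A'$ is obtained from $A$ by a switch of size $r$, where $r$ is a positive multiple of $4$, then $|\acc_b(A)-\acc_b(A')|=O(s^{1/2}r^{-1/4})$.
\end{lemma}

\begin{proof}
We give a protocol for $\mathrm{BHM}_r$. Set aside $2rk$ variables, named $(j,a,l)\in[r]\times\{0,1\}\times[k]$, for the $2r$ tuples affected by the switch. The labels of all other variables, and all other tuples of block $b$, are fixed in advance, in accordance with the part of $A$ that the switch leaves in place.

Alice gives the variable $(j,a,l)$ the label $v_l^{X_j\oplus a}$. Whatever $X_j$ is, she uses $v^0_l$ once and $v_l^1$ once, so the labeling is valid. (A bit is paired with its complement for the same purpose in~\cite{BS15}.)

Bob forms one tuple for each pair $(j,a)$. Let $e=\{j,j'\}$ be his edge at $j$. The tuple has the variable $(j,a,l)$ in each position $l\ne i$, and the variable $(j',a\oplus W_e,i)$ in position $i$. These tuples are disjoint. If the answer is $0$, then $X_{j'}\oplus a\oplus W_e=X_j\oplus a$, and the table of the block is $A$. If the answer is $1$, then every $i$-th coordinate is exchanged, and the table is $A'$.

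The players now rename all variables by a public, uniformly random permutation of $[n]$. Any two pairs (labeling, matching) with the same table differ by such a permutation. So the labeling $\tau$ is uniform, and given $\tau$, the matching is uniform among those with its table.

Alice knows $\tau$. She generates the earlier blocks, runs the algorithm on them, and sends its memory. Bob feeds it block $b$. For each $l$, the labels $v_l^0$ and $v^1_l$ share a cell, so Bob knows the set $\tau^{-1}(V_{b',i'})$ for every later block $b'$ and every $i'$. This is all he needs to generate the later null blocks and finish the run.

On every valid input, the algorithm therefore accepts with probability exactly $\acc_b(A)$ or exactly $\acc_b(A')$, according to the answer. If these differ by $\zeta>0$, then $O(\zeta^{-2})$ independent repetitions solve $\mathrm{BHM}_r$. Lemma~\ref{lem:bhm} gives $s\zeta^{-2}=\Omega(\sqrt r)$.
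\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a block $b$ and a box. Write the restrictions of the integer tables $R\pi^0_b$ and $R\pi^*_b$ to this box as two lists of tuples. By Lemma~\ref{lem:equal}, the lists contain the same multiset of labels in each coordinate. So one becomes the other if we permute each coordinate separately. Writing these permutations as products of transpositions, and doing so for all boxes, we pass from $R\pi_b^0$ to $R\pi^*_b$ by at most $kR$ switches of size one.

Let $A\ge r_bR\pi_b^0$ be a table. Multiply each table in this sequence by $r_b$ and add $A-r_bR\pi^0_b$. This connects $A$ to the table \eqref{eq:plant} by at most $kR$ switches of size $r_b$. By Lemma~\ref{lem:switch}, the two values of $\acc_b$ differ by $O(s^{1/2}N^{-1/4})$, uniformly in $A$.

Now start from the $*$-stream and replace its blocks by null blocks one at a time, from the last to the first. Averaging the preceding bound over $A$ shows that each step changes the acceptance probability by $O(s^{1/2}N^{-1/4})$. The number of blocks does not depend on $N$. Hence the acceptance probabilities of the $\yes$-stream and the $\no$-stream are both within $O(s^{1/2}N^{-1/4})$ of that of the all-null stream.

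By Lemma~\ref{lem:gap}, a correct algorithm accepts the $\yes$-stream with probability at least $2/3-o(1)$, and the $\no$-stream with probability at most $1/3+o(1)$. It follows that $s=\Omega(\sqrt N)=\Omega(\sqrt n)$.
\end{proof}

\section{Conclusion}

Below $\sqrt n$ space, streaming algorithms gain nothing over sketches on transitive Boolean predicates or on monarchy with at least five literals. They do gain on Max-2AND over alphabets of size at least six.

We have not determined whether the two thresholds agree for every Boolean predicate on literals. Our words support only one forecast magnitude below $1$, so a matched pair that is not two-level would need a further idea. The exact streaming threshold of Max-2AND$_q$ is also not determined here, and we have made no attempt to optimize $\rho_q$.

\section*{Use of AI assistance}
The results and text of this paper were produced by an AI system. Earlier results and ideas are credited where they are used.

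\appendix

\section{Math Tools}

We use the following standard form of the Azuma--Hoeffding inequality.

\begin{lemma}
\label{lem:azuma}
Let $Z$ be a function of independent uniformly random bijections whose domains have total size $T$. Suppose that exchanging two images in one bijection changes $Z$ by at most $2$. Then for every $\lambda>0$, each of $\Pr[Z\ge\E Z+\lambda]$ and $\Pr[Z\le\E Z-\lambda]$ is at most $\exp(-\lambda^2/(8T))$.
\end{lemma}

\begin{proof}
Reveal the $T$ images one at a time. For any two choices of the next image, the completions correspond bijectively through a single exchange. So the Doob martingale of $Z$ has increments of absolute value at most $2$, and the Azuma--Hoeffding inequality applies.
\end{proof}

\end{document}
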